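\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\coeff}{\mathrm{coeff}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Multilinear oscillatory integrals: top-degree coefficients and decay for nondegenerate phases}
\author{Claude}
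\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Christ, Li, Tao and Thiele asked whether a multilinear oscillatory integral with a nondegenerate polynomial phase must tend to zero with the frequency, uniformly over all bounded inputs. We prove that it does for any number of linear forms with arbitrary real coefficients. The same holds for pairwise transversal maps of any rank, and for every family of linear maps on $\RR^{3}$. The bound depends on the phase only through its top-degree coefficients, so it extends to smooth phases. For these families it also removes the rationality hypothesis from Christ's sublevel set theorem. Finally, we show that the result is optimal, in the sense that the decay can be arbitrarily slow.
\end{abstract}

\section{Introduction}

Let $\ell_{j}:\RR^{m}\to\RR^{k_{j}}$, $1\leq j\leq n$, be surjective linear maps, and let $P$ be a real polynomial on $\RR^{m}$. For a cutoff function $\eta$ and a large parameter $\lambda$, consider
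\begin{equation}
\int_{\RR^{m}}e^{\ii\lambda P(x)}\prod_{j=1}^{n}f_{j}(\ell_{j}x)\,\eta(x)\,dx.\label{eq:form}
\end{equation}
We want to know when \eqref{eq:form} tends to $0$ as $\lambda\to\infty$, uniformly over all measurable functions with $|f_{j}|\leq1$.

There is one evident obstruction. The phase is called \emph{degenerate} if $P=\sum_{j}p_{j}\circ\ell_{j}$ for some polynomials $p_{j}$, and then the choice $f_{j}=e^{-\ii\lambda p_{j}}$ removes all oscillation. Christ, Li, Tao and Thiele \cite{CLTT} asked whether this is the only obstruction. They posed the question both for decay like a power of $\lambda$ and for decay at an unspecified rate. The second form, restated by Christ in \cite[(1.3)]{ChrSub}, is the subject of this paper. Even when all the $\ell_{j}$ are linear forms, the general theorem of \cite{CLTT} is limited to $n<2m$.

We treat the question as one about anti-concentration: the function $P-\sum_{j}p_{j}\circ\ell_{j}$ should be spread out, however the measurable functions $p_{j}$ are chosen. For a polynomial alone, Glazer and Mikulincer \cite{GM} showed that variance, sublevel sets and Fourier decay are all controlled by the coefficients of top degree. They isolate these coefficients by pairing with orthogonal polynomials, which annihilate every term of lower order. Similarly, we use a differential operator that annihilates the functions of $\ell_{j}x$. This operator cannot be applied to the $f_{j}$ themselves, so we apply it to Lie algebra valued polynomials that describe them. This gives the following results.

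\begin{itemize}
\item If the kernels of the $\ell_{j}$ are pairwise transversal, apart from those of dimension one, then \eqref{eq:form} decays exactly when $P$ is nondegenerate. This settles the decay question for linear forms in every dimension, and for all maps on $\RR^{3}$.
\item The estimate is uniform in the lower order terms of the phase. It therefore holds for smooth phases that are nondegenerate almost everywhere.
\item For the same maps, the sets $\{|P-\sum_{j}p_{j}\circ\ell_{j}|\leq\eps\}$ have uniformly small volume. No arithmetic condition on the $\ell_{j}$ is needed.
\item No rate can be attached to these statements, already for four maps and a quadratic phase.
\end{itemize}

\section{Main results and related work}

\subsection{Definitions, notation and conventions}

If $\ker\ell_{i}\subseteq\ker\ell_{j}$, then $f_{j}$ can be absorbed into $f_{i}$. If some $\ell_{j}$ is injective, then every phase is degenerate. So we always assume that the kernels are nonzero and that none of them contains another.

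\begin{definition}
The family $\ell=(\ell_{1},\dots,\ell_{n})$ is \emph{transversal} if $\ker\ell_{i}+\ker\ell_{j}=\RR^{m}$ for all $i\neq j$. It is \emph{admissible} if this holds for all $i\neq j$ such that both kernels have dimension at least two.
\end{definition}

Every family of linear forms is transversal, and so is every family of maps of rank at most $m/2$ in general position. Every family of maps on $\RR^{3}$ is admissible.

For a real function $\varphi$ and $\eta\in L^{1}(\RR^{m})$, put
\[
\Lambda_{\eta}(\varphi):=\sup_{|f_{j}|\leq1}\left|\int e^{\ii\varphi(x)}\prod_{j=1}^{n}f_{j}(\ell_{j}x)\,\eta(x)\,dx\right|.
\]
Since $|\Lambda_{\eta}(\varphi)-\Lambda_{\eta'}(\varphi)|\leq\|\eta-\eta'\|_{1}$, decay needs to be checked only for a dense set of cutoffs.

A \emph{form} is a real homogeneous polynomial. On forms of degree $d$ we use the Bombieri inner product $\langle q,p\rangle_{B}:=q(\partial)p$. Let $\mathcal{D}_{d}$ be the space of degenerate forms of degree $d$. If $\deg P\leq d$, and $P_{d}$ is the homogeneous part of $P$ of degree $d$, we set
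\[
\coeff_{d}^{\ell}(P):=\min_{p\in\mathcal{D}_{d}}\|P_{d}-p\|_{B}.
\]
This is a relative version of the $d$-level content in \cite{GM}. Constants may depend on $\ell$, $d$ and $\eta$, but never on the $f_{j}$ or on the phase, unless we say so.

\subsection{Decay of multilinear oscillatory integrals}

Our main theorem says that a large top-degree part forces cancellation.

\begin{theorem}\label{thm:main}
Let $\ell$ be admissible, let $d\geq1$ and let $\eta\in L^{1}(\RR^{m})$. There is a function $\rho=\rho_{\ell,d,\eta}$, with $\rho(t)\to0$ as $t\to\infty$, such that every real polynomial $P$ of degree at most $d$ satisfies
\[
\Lambda_{\eta}(P)\leq\rho\big(\coeff_{d}^{\ell}(P)\big).
\]
\end{theorem}

This is a multilinear counterpart of the van der Corput estimate \cite[Theorem 5]{GM}. As there, nothing is assumed about the remaining coefficients, which lets us apply the theorem to Taylor polynomials. We call a smooth real function \emph{nondegenerate at $x$} if one of its Taylor polynomials at $x$ is nondegenerate.

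\begin{corollary}\label{cor:decay}
Let $\ell$ be admissible.
\begin{enumerate}
\item A real polynomial $P$ is nondegenerate if and only if $\Lambda_{\eta}(\lambda P)\to0$ as $|\lambda|\to\infty$, for every $\eta\in L^{1}(\RR^{m})$.
\item If $\varphi$ is smooth on an open set $\Omega$ and nondegenerate at almost every point, then $\Lambda_{\eta}(\lambda\varphi)\to0$ as $|\lambda|\to\infty$, for every $\eta\in L^{1}(\Omega)$.
\end{enumerate}
\end{corollary}

Earlier results give power decay under stronger hypotheses. In \cite{CLTT} it is proved when all kernels are one-dimensional, and for $n<2m$ linear forms in general position. It is also proved there for \emph{simply nondegenerate} phases, for which $\prod_{j}(w_{j}\cdot\nabla)P\not\equiv0$ with some $w_{j}\in\ker\ell_{j}$. Greenblatt \cite{Gre} extended the last case to smooth phases. Christ \cite{ChrRed} relaxed the dimensional restrictions, and Christ and Oliveira e Silva \cite{COS} treated trilinear forms. Dong, Maldague and Villano \cite{DMV} handled special cases with $n\geq2m$. The following example, of a kind described in \cite{CLTT}, shows what is gained.

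\begin{example}
Let $\ell_{j}(x)=v_{j}\cdot x$, where $v_{1},\dots,v_{n}\in\RR^{3}$ span distinct lines on the cone $\xi_{3}^{2}=\xi_{1}^{2}+\xi_{2}^{2}$. The wave operator annihilates every function of $\ell_{j}x$, but not $P=x_{3}^{2}$. Hence $P$ is nondegenerate. For $n\geq6$ it is not simply nondegenerate, and the condition $n<2m$ fails. Corollary \ref{cor:decay} gives decay for every $n$ and every choice of the $v_{j}$.
\end{example}

\paragraph{Sublevel set estimates:}
For a set $B$ of finite volume, write
\[
S_{B}(\varphi,\eps):=\sup_{p_{1},\dots,p_{n}}\Vol\Big\{x\in B:\Big|\varphi(x)-\sum_{j}p_{j}(\ell_{j}x)\Big|\leq\eps\Big\},
\]
where the $p_{j}$ range over all real measurable functions. Using the multidimensional Szemer\'edi theorem, Christ \cite{ChrSub} proved that $S_{B}(P,\eps)\to0$ for nondegenerate $P$, provided that the $\ell_{j}$ have integer matrices in suitable coordinates. He asked whether this hypothesis is superfluous. For admissible families it is.

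\begin{corollary}\label{cor:sublevel}
Let $\ell$ be admissible, and let $\varphi$ be as in Item 2 of Corollary \ref{cor:decay}, for instance a nondegenerate polynomial. If $B\subseteq\Omega$ has finite volume, then $S_{B}(\varphi,\eps)\to0$ as $\eps\to0$.
\end{corollary}

Christ's theorem does not require admissibility, so neither result contains the other.

\subsection{The rate of decay}

Our proof gives no information on $\rho$. In this generality that cannot be avoided.

\begin{proposition}\label{prop:slow}
For $t\in(0,1)$, consider the transversal maps
\[
x,\quad y,\quad x+y,\quad x+ty,\qquad(x,y)\in\RR^{2}\times\RR^{2}.
\]
Let $P(x,y)=\det(x,y)$, $B=[0,1]^{4}$ and $\eta=\mathbf{1}_{B}$. Then $P$ is nondegenerate for every $t$. Moreover, for any positive function $r$ with $r(\lambda)\to0$ as $\lambda\to\infty$, there is a $t$ such that
\[
\limsup_{\lambda\to\infty}\frac{\Lambda_{\eta}(\lambda P)}{r(\lambda)}=\limsup_{\lambda\to\infty}\frac{S_{B}(P,1/\lambda)}{r(\lambda)}=\infty.
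\]
\end{proposition}

So Corollaries \ref{cor:decay} and \ref{cor:sublevel} are the strongest statements that follow from nondegeneracy alone.\footnote{The 2003 preprint version of \cite{CLTT} states a power bound for sublevel sets for all maps. The later paper \cite{ChrSub} treats this as open, and Proposition \ref{prop:slow} shows that it cannot hold.}

\subsection{Further discussion and future directions}\label{subsec:discussion}

Two of our steps have parallels in \cite{GM}. The first is the top-degree pairing, which is set up in Section \ref{sec:orthogonal} and applied in Proposition \ref{prop:nil}. The second is Lemma \ref{lem:vdc}, which resembles their van der Corput estimate: one large coefficient makes a derivative large outside a small set, after which only one-dimensional oscillation is needed.

The ingredients have the following origins. Christ \cite{ChrSub} suggested attacking the problem through inverse theorems for the Gowers norms, and we use the theorem of Green, Tao and Ziegler \cite{GTZ}. The Cauchy--Schwarz and duality arguments that lead to it are standard, see \cite{GT10,Man21}. The invariance step in Lemma \ref{lem:vdc} goes back to Shah \cite{Shah}. Lemma \ref{lem:normal} is a variant of the factorization theorem in \cite{GT12}, and related nonstandard decompositions appear in \cite{PS}. For integer forms the problem is close to the true complexity problem of Gowers and Wolf \cite{GW,Man21}, where Altman \cite{Alt} described orbits through their Lie algebra coefficients. In that setting Manners \cite{Man18} used bracket polynomials to show that bounds must depend on the coefficients of the forms. The functions in Proposition \ref{prop:slow} are of the same type.

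What allows us to handle real coefficients is a normal form that commutes with every real linear substitution. It is computed for each function separately, and it remains a normal form for the joint orbit.

We do not settle the question for all families. It remains open here when two kernels of dimension at least two fail to span, which first happens in $\RR^{4}$. Two of the $f_{j}$ can then share an arbitrary function of their common variables, and Gowers norms no longer control \eqref{eq:form}. This is the only obstacle for our method, since Sections \ref{sec:orthogonal} and \ref{sec:nil} hold for all linear maps. It would also be interesting to find the rate of decay under Diophantine conditions on $\ell$.

\section{Orthogonal polynomials and degenerate phases}\label{sec:orthogonal}

Let $U_{j}:=(\ker\ell_{j})^{\perp}$ be the row space of $\ell_{j}$. For $d\geq1$, let $\mathcal{I}_{d}$ be the space of forms of degree $d$ that vanish on $U_{1}\cup\dots\cup U_{n}$.

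\begin{lemma}\label{lem:dual}
Let $\ell$ be any family, and let $P$ be a real polynomial of degree at most $d$.
\begin{enumerate}
\item If $q\in\mathcal{I}_{d}$, then $q(\partial)(f\circ\ell_{j})=0$ for every $j$ and every smooth $f$.
\item $\mathcal{I}_{d}$ is the orthogonal complement of $\mathcal{D}_{d}$. In particular,
\[
\coeff_{d}^{\ell}(P)=\max\{q(\partial)P:q\in\mathcal{I}_{d},\ \|q\|_{B}\leq1\}.
\]
\item If $Z$ is a standard Gaussian vector and each $p_{j}(\ell_{j}Z)$ is square integrable, then
\[
\EE\Big[\Big(P(Z)-\sum_{j}p_{j}(\ell_{j}Z)\Big)^{2}\Big]\geq\coeff_{d}^{\ell}(P)^{2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule, $q(\partial)(f\circ\ell_{j})=\big((q\circ\ell_{j}^{T})(\partial)f\big)\circ\ell_{j}$, and $q\circ\ell_{j}^{T}=0$. This is Item 1. The space $\mathcal{D}_{d}$ is spanned by the powers $(\xi\cdot x)^{d}$ with $\xi\in\bigcup_{j}U_{j}$, and $\langle q,(\xi\cdot x)^{d}\rangle_{B}=d!\,q(\xi)$. This gives Item 2.

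For Item 3, let $q=\sum_{I}q_{I}\xi^{I}\in\mathcal{I}_{d}$ and put $H_{q}:=\sum_{I}q_{I}H_{I}$, where the $H_{I}$ are the monic Hermite polynomials. Then $\EE[H_{q}(Z)^{2}]=\|q\|_{B}^{2}$, and $\EE[H_{q}(Z)F(Z)]=\EE[q(\partial)F(Z)]$ for every polynomial $F$. By Item 1 and the density of polynomials, $H_{q}(Z)$ is orthogonal to each $p_{j}(\ell_{j}Z)$. Its inner product with $P(Z)$ is the constant $q(\partial)P$. Now use the Cauchy--Schwarz inequality and Item 2.
\end{proof}

The first two items are essentially contained in \cite[Section 3]{CLTT}, and they are the ones used below. The third is the argument of \cite[Theorem 1]{GM}, with sums of functions of the $\ell_{j}x$ in place of constants. It shows that the $L^{2}$ version of our problem has a dimension-free answer for all maps. In \cite{GM} one passes from such a bound to sublevel sets by the Carbery--Wright inequality \cite{CW}. Here the $p_{j}$ are not polynomials, and by Proposition \ref{prop:slow} no inequality of that kind is available. Instead we will apply $q(\partial)$ inside a Lie algebra.

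A polynomial is degenerate if and only if all its homogeneous parts are. So, by Item 2,
\begin{equation}
\varphi\text{ is nondegenerate at }x\iff q(\partial)\varphi(x)\neq0\text{ for some }d\geq1\text{ and }q\in\mathcal{I}_{d}.\label{eq:pointwise}
\end{equation}

\section{Polynomial maps into nilmanifolds}\label{sec:nil}

A \emph{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice. It is compact, and we write $dp$ for its invariant probability measure. A map $g:\RR^{k}\to G$ is \emph{polynomial} if $\log g$ is a polynomial with values in the Lie algebra $\fg$. Its degree and coefficients are those of $\log g$. By the Baker--Campbell--Hausdorff formula, a product of two polynomial maps is polynomial, with degree and coefficients bounded in terms of those of the factors.

A subalgebra of $\fg$ is \emph{rational} if it is spanned by elements of $\log\Gamma$. A \emph{horizontal character} is a continuous homomorphism $\chi:G\to\RR$ with $\chi(\Gamma)\subseteq\ZZ$. We use the following standard facts (see \cite[Chapter 5]{CG}).

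There are countably many rational subalgebras, and they are closed under intersection. The center is rational, and so is the kernel of a horizontal character. If $G$ is nontrivial, it has a nonzero horizontal character. If $\fh$ is rational and $H=\exp\fh$, then $H\cap\Gamma$ is a lattice in $H$. If $H$ is also normal, then $G/H\Gamma$ is a nilmanifold. A discrete subgroup is a lattice exactly when its logarithms span $\fg$, and it is then Zariski dense.

Our one-dimensional input is the classical theorem on nilflows.

\begin{theorem}[\cite{AGH,Parry}]\label{thm:flow}
Let $Y\in\fg$ lie in no proper rational subalgebra. Then, for every continuous $F$ on $G/\Gamma$,
\[
\lim_{T\to\infty}\frac{1}{T}\int_{0}^{T}F(\exp(tY)\Gamma)\,dt=\int_{G/\Gamma}F(p)\,dp.
\]
\end{theorem}

Throughout this section we fix a nonprincipal ultrafilter $\mathcal{U}$ on $\NN$, and we write $\RR^{*}=\RR^{\NN}/\mathcal{U}$. Let $\mathcal{O}\subset\RR^{*}$ consist of the classes of bounded sequences. Elements outside $\mathcal{O}$ are called \emph{unbounded}. A sequence of polynomial maps $g_{\nu}$ of bounded degree is regarded as one polynomial map $g$ with coefficients in $\RR^{*}$.

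\subsection{A van der Corput lemma on nilmanifolds}

For $G=\RR$, the next lemma is the familiar fact that one large coefficient forces Fourier decay. In general it is a continuous analogue of the equidistribution theorem in \cite{GT12}. We give a direct proof.

\begin{lemma}\label{lem:vdc}
Let $g_{\nu}:\RR^{m}\to G$ be polynomial maps of bounded degree. Suppose that, for every nonzero horizontal character $\chi$, some nonconstant monomial of $\chi\circ g$ has an unbounded coefficient. Then, for every $\Phi\in C_{c}(\RR^{m}\times G/\Gamma)$,
\[
\lim_{\nu\to\mathcal{U}}\int\Phi(x,g_{\nu}(x)\Gamma)\,dx=\iint\Phi(x,p)\,dp\,dx.
\]
\end{lemma}

\begin{proof}
The left side defines a Radon measure $\mu$, whose first marginal is Lebesgue measure. We use induction on $\dim G$, the trivial group being clear. The hypothesis passes to quotients, so we may assume the following.

\begin{quote}
$(*)$ If $N=\exp\fn$ for a nonzero rational ideal $\fn$, then the image of $\mu$ in $\RR^{n'}\times G/N\Gamma$, with $n'=m$, is the product of Lebesgue measure and the invariant measure.
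\end{quote}

\emph{A large derivative.} The logarithmic derivatives $\omega_{i}=(\partial_{i}g)g^{-1}$ are $\fg$-valued polynomials of bounded degree, and $d\chi(\omega_{i})=\partial_{i}(\chi\circ g)$. Hence, for some $i$, the norm $a_{\nu}$ of the coefficient vector of $\omega_{i,\nu}$ tends to infinity along $\mathcal{U}$. Set
\[
Y:=\lim_{\nu\to\mathcal{U}}\omega_{i,\nu}/a_{\nu}.
\]
This is a nonzero polynomial from $\RR^{m}$ to $\fg$.

For $W\in\fg$ and smooth, compactly supported $\Phi$, write $(W\Phi)(x,p)=\frac{d}{dt}\big|_{t=0}\Phi(x,\exp(tW)p)$. Then
\[
0=\int\partial_{i}\big[\Phi(x,g_{\nu}(x)\Gamma)\big]\,dx=\int\big(\partial_{i}\Phi+\omega_{i,\nu}(x)\Phi\big)(x,g_{\nu}(x)\Gamma)\,dx.
\]
Dividing by $a_{\nu}$ and passing to the limit gives $\int Y(x)\Phi\,d\mu=0$. Apply this to $\Phi\circ T_{t}$, where
\[
T_{t}(x,p):=(x,\exp(tY(x))p).
\]
We find that $\mu$ is invariant under the flow $T_{t}$.

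\emph{The exceptional set.} Let $\fn\neq0$ be the smallest rational subalgebra that contains $\Ad(h^{-1})Y(x)$ for all $(x,h)\in\RR^{m}\times G$. For $\gamma\in\Gamma$, the subalgebra $\Ad(\gamma)\fn$ is rational and contains the same vectors, so it equals $\fn$. By Zariski density, $\fn$ is an ideal.

Let $\mathcal{E}$ be the set of pairs $(x,h)$ for which $\Ad(h^{-1})Y(x)$ lies in a proper rational subalgebra of $\fn$. This is a countable union of proper algebraic subsets, so it is null. It is invariant under multiplying $h$ on the right by $\Gamma$, or by the center of $G$. Applying $(*)$ to the center, we see that the image of $\mathcal{E}$ in $\RR^{m}\times G/\Gamma$ is $\mu$-null.

\emph{One-dimensional averaging.} Let $(x,h)\notin\mathcal{E}$ and $N=\exp\fn$. Since
\[
\exp(tY(x))h\Gamma=h\exp\big(t\Ad(h^{-1})Y(x)\big)\Gamma,
\]
Theorem \ref{thm:flow} shows that the time averages of $\Phi\circ T_{t}$ at $(x,h\Gamma)$ converge to
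\[
\Phi^{N}(x,h\Gamma):=\int_{N/(N\cap\Gamma)}\Phi(x,hv\Gamma)\,dv.
\]
By invariance and dominated convergence, $\int\Phi\,d\mu=\int\Phi^{N}d\mu$. The function $\Phi^{N}$ descends to $\RR^{m}\times G/N\Gamma$. By $(*)$, its integral equals $\iint\Phi\,dp\,dx$.
\end{proof}

\subsection{Separating the large coefficients}

The set $\mathcal{O}$ is a subspace of the real vector space $\RR^{*}$. We choose, once and for all, a real linear complement:
\[
\RR^{*}=\mathcal{O}\oplus\mathcal{L}.
\]
Two properties of $\mathcal{L}$ matter. Each of its nonzero elements is unbounded. Also, polynomials with coefficients in $\mathcal{L}$ keep this property under every fixed real linear map, whether it acts on the variables or on the values.

\begin{lemma}\label{lem:normal}
Let $g_{\nu}:\RR^{k}\to G$ be polynomial maps of bounded degree. Then
\[
g(u)=b(u)\exp(X(u))\,\gamma,
\]
where $b$ is a polynomial map with coefficients in $\mathcal{O}$, $X$ is a $\fg$-valued polynomial with coefficients in $\mathcal{L}$ and $X(0)=0$, and $\gamma$ is a sequence in $\Gamma$.
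\end{lemma}

\begin{proof}
As $G/\Gamma$ is compact, $g(0)=b_{0}\gamma$ with $b_{0}$ bounded and $\gamma$ a sequence in $\Gamma$. Replacing $g$ by $b_{0}^{-1}g\gamma^{-1}$, we may assume that $g(0)=1$.

Let $\fg=\fg_{1}\supseteq\fg_{2}\supseteq\cdots$ be the lower central series. Suppose that $g=b\exp(X)\exp(R)$, where $b$ and $X$ are as required, $b(0)=1$, and $R$ is a $\fg_{i}$-valued polynomial with $R(0)=0$. For $i=1$ we may take $b=1$ and $X=0$. Split $R=R'+R''$, with coefficients in $\mathcal{O}$ and $\mathcal{L}$ respectively. Both parts take values in $\fg_{i}$, which is central modulo $\fg_{i+1}$. Therefore
\[
g=\big(b\exp(R')\big)\exp(X+R'')\exp(\widetilde{R}),
\]
with $\widetilde{R}$ a $\fg_{i+1}$-valued polynomial that vanishes at $0$. After finitely many steps the remainder is zero.
\end{proof}

\subsection{Decay against functions on nilmanifolds}

We can now prove Theorem \ref{thm:main} for inputs that come from nilmanifolds. This is the step in which the top-degree pairing is used.

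\begin{proposition}\label{prop:nil}
Let $\ell$ be any family and let $q\in\mathcal{I}_{d}$. Let $P_{\nu}$ be real polynomials of degree at most $d$ with $|q(\partial)P_{\nu}|\to\infty$. For each $j$, let $F_{j}$ be a continuous function on a nilmanifold $G_{j}/\Gamma_{j}$, and let $g_{j,\nu}:\RR^{k_{j}}\to G_{j}$ be polynomial maps of bounded degree. Then, for every $\eta\in C_{c}(\RR^{m})$,
\[
\lim_{\nu\to\mathcal{U}}\int e^{\ii P_{\nu}(x)}\prod_{j=1}^{n}F_{j}\big(g_{j,\nu}(\ell_{j}x)\Gamma_{j}\big)\,\eta(x)\,dx=0.
\]
\end{proposition}

\begin{proof}
Write $g_{j}=b_{j}\exp(X_{j})\gamma_{j}$ as in Lemma \ref{lem:normal}. We may assume that $P(0)=0$. Split $P=b_{0}+X_{0}$ into polynomials of degree at most $d$, with coefficients in $\mathcal{O}$ and $\mathcal{L}$. Put
\[
G=\RR\times G_{1}\times\dots\times G_{n},\qquad\Gamma=2\pi\ZZ\times\Gamma_{1}\times\dots\times\Gamma_{n},
\]
and
\[
b=(b_{0},b_{1}\circ\ell_{1},\dots,b_{n}\circ\ell_{n}),\qquad X=(X_{0},X_{1}\circ\ell_{1},\dots,X_{n}\circ\ell_{n}).
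\]
With $F(t,p_{1},\dots,p_{n})=e^{\ii t}\prod_{j}F_{j}(p_{j})$, the integral in question is
\begin{equation}
\int F\big(b(x)\exp(X(x))\Gamma\big)\,\eta(x)\,dx.\label{eq:joint}
\end{equation}

Since the $\ell_{j}$ are fixed real linear maps, $X$ still has coefficients in $\mathcal{L}$. So we can write $X=\sum_{a}c_{a}W_{a}$, a finite sum in which the $c_{a}\in\mathcal{L}$ are linearly independent over $\RR$, and the $W_{a}:\RR^{m}\to\fg$ are ordinary polynomials with $W_{a}(0)=0$. Let $\fh$ be the smallest rational subalgebra containing all coefficients of all the $W_{a}$, and let $H=\exp\fh$.

Let $\chi$ be a nonzero horizontal character of $H$. By the minimality of $\fh$, some $d\chi\circ W_{a}$ is nonzero. Hence a nonconstant monomial of $\chi(\exp X)=\sum_{a}c_{a}\,d\chi\circ W_{a}$ has a coefficient in $\mathcal{L}\setminus\{0\}$, and this coefficient is unbounded. So Lemma \ref{lem:vdc} applies to $\exp X$ in $H/(H\cap\Gamma)$. Along $\mathcal{U}$, the maps $b_{\nu}$ converge locally uniformly to a polynomial map $b_{\infty}$. Thus the limit of \eqref{eq:joint} is
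\begin{equation}
\int\eta(x)\int_{H/(H\cap\Gamma)}F\big(b_{\infty}(x)h\Gamma\big)\,dh\,dx.\label{eq:limit}
\end{equation}

Now apply $q(\partial)$ to $X$. By Item 1 of Lemma \ref{lem:dual}, it annihilates each $X_{j}\circ\ell_{j}$, whatever the degree of $X_{j}$. So
\[
\sum_{a}c_{a}\,q(\partial)W_{a}=q(\partial)X=(q(\partial)X_{0},0,\dots,0).
\]
The constant $q(\partial)X_{0}=q(\partial)P-q(\partial)b_{0}$ is unbounded, and in particular nonzero. By the linear independence of the $c_{a}$, some $q(\partial)W_{a}$ is a nonzero multiple of $(1,0,\dots,0)$. Derivatives of $W_{a}$ take values in $\fh$, so $(1,0,\dots,0)\in\fh$.

It follows that $H$ contains the central element $\exp(\pi,0,\dots,0)$. Translation by this element preserves $dh$ and changes the sign of $F$. The inner integral in \eqref{eq:limit} therefore vanishes for every $x$.
\end{proof}

\section{Decay for arbitrary bounded functions}

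\subsection{Reduction to nilmanifolds}

Let $\mathcal{C}$ denote complex conjugation. For $s\geq2$ and a bounded, compactly supported $f$ on $\RR^{k}$, the Gowers norm is given by
\[
\|f\|_{U^{s}}^{2^{s}}=\iint\prod_{\omega\in\{0,1\}^{s}}\mathcal{C}^{|\omega|}f(u+\omega\cdot h)\,du\,dh,\qquad h\in(\RR^{k})^{s}.
\]
On $\ZZ^{k}$ we use the same formula with sums. For a function on $[N]=\{1,\dots,N\}$, extended by zero, $\|f\|_{U^{s}[N]}:=\|f\|_{U^{s}(\ZZ)}/\|\mathbf{1}_{[N]}\|_{U^{s}(\ZZ)}$.

\begin{lemma}\label{lem:neumann}
Let $\ell$ be transversal, $\eta\in C_{c}^{\infty}(\RR^{m})$, $\deg P\leq d$ and $s=n+d$. Fix $j$. If $f_{j}$ is bounded and compactly supported, and $|f_{i}|\leq1$ for $i\neq j$, then
\[
\left|\int e^{\ii P(x)}\prod_{i=1}^{n}f_{i}(\ell_{i}x)\,\eta(x)\,dx\right|\leq C\|f_{j}\|_{U^{s+1}}.
\]
\end{lemma}

\begin{proof}
By transversality, $\ell_{j}$ maps $\ker\ell_{i}$ onto $\RR^{k_{j}}$ for each $i\neq j$. So there are linear right inverses $\sigma_{1},\dots,\sigma_{s}$ of $\ell_{j}$ such that each $\ell_{i}$, $i\neq j$, annihilates at least one of them. Let $Y_{1},\dots,Y_{s}$ be independent and uniform on $[0,1]^{k_{j}}$. Replace $x$ by $x+\sum_{a}\sigma_{a}Y_{a}$ and take the expectation. Only $x$ in a fixed ball contribute. On this ball we remove $\eta$ by Fourier inversion, which adds a linear function to $P$ and costs a constant factor.

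Fix $x$. Each factor $f_{i}$ with $i\neq j$ does not depend on one of the $Y_{a}$. The same is true of each monomial of the phase, because $d<s$. Hence $s$ applications of the Cauchy--Schwarz inequality bound the expectation by $\beta(\ell_{j}x)^{1/2^{s}}$, where
\[
\beta(u)=\EE\prod_{\omega\in\{0,1\}^{s}}\mathcal{C}^{|\omega|}f_{j}\Big(u+\sum_{a}Y_{a}^{\omega_{a}}\Big)\geq0,
\]
and $Y^{0},Y^{1}$ are independent copies of $(Y_{1},\dots,Y_{s})$. By H\"older's inequality, our integral is at most $C(\int\beta)^{1/2^{s}}$.

Put $A(h)=\int\prod_{\omega}\mathcal{C}^{|\omega|}f_{j}(u+\omega\cdot h)\,du$. The density of $Y^{1}-Y^{0}$ is at most $1$, so
\[
\int\beta(u)\,du=\EE A(Y^{1}-Y^{0})\leq\|A\|_{2}=\|f_{j}\|_{U^{s+1}}^{2^{s}}.\qedhere
\]
\end{proof}

The deep input to the proof is the following inverse theorem.

\begin{theorem}[{\cite[Theorem 1.3]{GTZ}}]\label{thm:GTZ}
For $s\geq2$ and $\delta>0$ there are constants $c,C>0$ and finitely many nilmanifolds, each with a Riemannian metric, with the following property. Let $N\geq1$, and let $f:[N]\to\mathbb{C}$ satisfy $|f|\leq1$ and $\|f\|_{U^{s}[N]}\geq\delta$. Then, for one of these nilmanifolds $G/\Gamma$, there are $g,h\in G$ and a $C$-Lipschitz function $F$ with $|F|\leq1$ such that
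\[
\Big|\frac{1}{N}\sum_{z\in[N]}f(z)F(g^{z}h\Gamma)\Big|\geq c.
\]
\end{theorem}

Since the $\ell_{j}$ need not preserve any lattice, we require a version in which the orbit is polynomial in a real variable. We obtain it by a suspension, following the construction in \cite[Appendix C]{GTZ}.

\begin{lemma}\label{lem:inverse}
Let $K\subset\RR^{k}$ be bounded, $s\geq2$ and $\delta>0$. There are $c>0$, $D\in\NN$ and finitely many pairs $(G/\Gamma,F)$, with $F$ continuous and $|F|\leq1$, such that the following holds. If $f$ is supported in $K$, $|f|\leq1$ and $\|f\|_{U^{s}}\geq\delta$, then
\[
\left|\int f(u)F(g(u)\Gamma)\,du\right|\geq c
\]
for one of these pairs and some polynomial map $g:\RR^{k}\to G$ of degree at most $D$.
\end{lemma}

\begin{proof}
We may assume that $K\subseteq[0,1)^{k}$. Our constants will not depend on $N$. So, by approximation in $L^{1}$, we may also assume that $f(u)=a(\lfloor Nu\rfloor)$, where $|a|\leq1$ and $a$ is supported in $Q=\{0,\dots,N-1\}^{k}$.

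In the integral defining $\|f\|_{U^{s}}$, fix the fractional parts of $Nu$ and $Nh$. What remains is a Gowers inner product of translates of $a$. The Gowers--Cauchy--Schwarz inequality then gives
\[
\|f\|_{U^{s}}^{2^{s}}\leq N^{-k(s+1)}\|a\|_{U^{s}(\ZZ^{k})}^{2^{s}}.
\]
The affine map $\iota(z)=1+\sum_{i}(2N)^{i-1}z_{i}$ embeds $Q$ in $[(2N)^{k}]$. A relation $z+z'=z''+z'''$ holds in $Q$ if and only if it holds for the images. Hence $\iota$ preserves the unnormalized Gowers norms, and Theorem \ref{thm:GTZ} applies. We obtain
\begin{equation}
\Big|N^{-k}\sum_{z\in Q}a(z)F_{0}(p_{0}(z)\Gamma_{0})\Big|\geq c_{0},\qquad p_{0}(t)=\exp\big(\iota(t)\log g_{0}\big)h_{0}.\label{eq:discrete}
\end{equation}
By the Arzel\`a--Ascoli theorem, we may take $(G_{0}/\Gamma_{0},F_{0})$ from a finite list.

Let $\mathfrak{l}_{1}\supseteq\mathfrak{l}_{2}\supseteq\cdots$ be the lower central series of the Lie algebra of $G_{0}$, and put $\mathfrak{l}_{0}=\mathfrak{l}_{1}$. The polynomials $\sum_{I}t^{I}Y_{I}$ on $\RR^{k}$ with $Y_{I}\in\mathfrak{l}_{|I|}$ form a finite-dimensional nilpotent Lie algebra. Its group $\mathcal{P}$ consists of polynomial maps $\RR^{k}\to G_{0}$, and it contains $p_{0}$. The subgroup
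\[
\mathcal{P}_{\ZZ}=\{p\in\mathcal{P}:p(\ZZ^{k})\subseteq\Gamma_{0}\}
\]
is discrete. It contains $\exp(t^{I}Y)$ for all $Y\in\mathfrak{l}_{|I|}\cap\log\Gamma_{0}$, so it is a lattice.

Let $\RR^{k}$ act on $\mathcal{P}$ by translation, so that $vpv^{-1}=p(\cdot+v)$, and set
\[
G=\mathcal{P}\rtimes\RR^{k},\qquad\Gamma=\mathcal{P}_{\ZZ}\rtimes\ZZ^{k}.
\]
The group $G$ is nilpotent, because each bracket either lowers the degree in $t$ or moves down the lower central series. Every point of $G/\Gamma$ has the form $vp\Gamma$, with $v\in[0,1)^{k}$ and $p\mathcal{P}_{\ZZ}$ uniquely determined. Fix a nonzero continuous $\psi$ with $0\leq\psi\leq1$ and compact support in $(0,1)^{k}$. Then
\[
F(vp\Gamma):=\psi(v)F_{0}(p(0)\Gamma_{0})
\]
is a continuous function on $G/\Gamma$. For $t\in\RR^{k}$ it satisfies
\[
F(tp_{0}\Gamma)=\psi(t-\lfloor t\rfloor)\,F_{0}(p_{0}(\lfloor t\rfloor)\Gamma_{0}).
\]
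Take $g(u)=(Nu)p_{0}$, a product in $G$. This is a polynomial map whose degree is at most the nilpotency step of $G$. The integral $\int f(u)F(g(u)\Gamma)\,du$ equals $\int\psi$ times the average in \eqref{eq:discrete}, which completes the proof.
\end{proof}

\subsection{Admissible families -- Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $n$, for all $d$ and $\eta$ at once. Suppose that the theorem fails. Then there are $\eta\in C_{c}^{\infty}(\RR^{m})$, $\delta>0$ and polynomials $P_{\nu}$ of degree at most $d$ with
\[
\coeff_{d}^{\ell}(P_{\nu})\to\infty\quad\text{and}\quad\Lambda_{\eta}(P_{\nu})>\delta.
\]
By Item 2 of Lemma \ref{lem:dual}, after passing to a subsequence there is a fixed $q\in\mathcal{I}_{d}$ with $|q(\partial)P_{\nu}|\to\infty$.

\emph{Case 1: $\ell$ is transversal.} This includes $n=1$. Fix $\nu$, and choose $f_{1},\dots,f_{n}$ for which the integral exceeds $\delta$ in absolute value. We replace these functions one at a time. Suppose that before step $j$ the integral is at least $\delta_{j}$ in absolute value, with $\delta_{j}>0$ independent of $\nu$. Let $h$ be the density of the push-forward under $\ell_{j}$ of
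\[
e^{\ii P_{\nu}(x)}\prod_{i\neq j}f_{i}(\ell_{i}x)\,\eta(x)\,dx.
\]
Then $|h|\leq C$, and $h$ is supported in a fixed compact set. We have $\delta_{j}\leq|\int hf_{j}|\leq C\|h\|_{2}$. Also, $\|h\|_{2}^{2}$ is our integral with $\overline{h}$ in place of $f_{j}$, so Lemma \ref{lem:neumann} gives
\[
\|h\|_{U^{n+d+1}}\geq c\,\delta_{j}^{2}.
\]
By Lemma \ref{lem:inverse}, we may replace $f_{j}$ by a function $F_{j}(g_{j,\nu}(\cdot)\Gamma_{j})$ and keep the integral above some $\delta_{j+1}>0$. Here $\delta_{j+1}$, the bound on the degree of $g_{j,\nu}$, and the finite list containing $(G_{j}/\Gamma_{j},F_{j})$ are independent of $\nu$.

After $n$ steps, pass to a subsequence along which all the pairs $(G_{j}/\Gamma_{j},F_{j})$ are constant. This contradicts Proposition \ref{prop:nil}.

\emph{Case 2: $\ell$ is not transversal.} Then $n\geq2$, and by admissibility some kernel is a line, say $\ker\ell_{1}=\RR w$. The form $q$ vanishes on $U_{1}=w^{\perp}$, so $q(\xi)=(w\cdot\xi)q'(\xi)$. For $j\geq2$ we have $w\notin\ker\ell_{j}$, so $w\cdot\xi$ is not identically zero on $U_{j}$. Hence $q'$ vanishes on $U_{2},\dots,U_{n}$. In particular $q'$ is not constant, and $d\geq2$.

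For $t\in\RR$, put
\[
P_{\nu,t}(x)=P_{\nu}(x+tw)-P_{\nu}(x),\qquad\eta_{t}(x)=\eta(x+tw)\overline{\eta(x)}.
\]
Integrate first along the lines parallel to $w$, on which $f_{1}\circ\ell_{1}$ is constant, and apply the Cauchy--Schwarz inequality. This gives
\[
\Lambda_{\eta}(P_{\nu})^{2}\leq C\int_{\RR}\Lambda'_{\eta_{t}}(P_{\nu,t})\,dt,
\]
where $\Lambda'$ refers to the admissible family $(\ell_{2},\dots,\ell_{n})$. The polynomial $P_{\nu,t}$ has degree at most $d-1$, and $q'(\partial)P_{\nu,t}=t\,q(\partial)P_{\nu}$. By Lemma \ref{lem:dual} and the induction hypothesis, the integrand tends to $0$ for every $t\neq0$. It is dominated by the integrable function $\|\eta_{t}\|_{1}$. So $\Lambda_{\eta}(P_{\nu})\to0$, a contradiction.
\end{proof}

\subsection{Smooth phases and sublevel sets}

\begin{proof}[Proof of Corollary \ref{cor:decay}]
We begin with Item 2. By \eqref{eq:pointwise}, the open sets $\{q(\partial)\varphi\neq0\}$ cover almost all of $\Omega$. Using approximation in $L^{1}$ and a partition of unity, we may assume that $\eta$ is smooth and compactly supported in one of them, with $q\in\mathcal{I}_{d}$. In this proof constants may depend on $\varphi$.

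Put $r=|\lambda|^{-1/(d+1/2)}$. In the integral defining $\Lambda_{\eta}(\lambda\varphi)$, replace $x$ by $x+ry$ and average over $y\in[0,1]^{m}$. Replacing $\eta(x+ry)$ by $\eta(x)$ costs $O(r)$. For $x$ in the support of $\eta$, let $P_{x}(y)$ be the Taylor polynomial of degree $d$ of $y\mapsto\lambda\varphi(x+ry)$. The remainder is $O(|\lambda|r^{d+1})=O(r^{1/2})$. Therefore
\[
\Lambda_{\eta}(\lambda\varphi)\leq\|\eta\|_{1}\sup_{x\in\operatorname{supp}\eta}\Lambda_{\mathbf{1}_{[0,1]^{m}}}(P_{x})+O(r^{1/2}).
\]
On the other hand,
\[
|q(\partial)P_{x}|=|\lambda|r^{d}\,|q(\partial)\varphi(x)|\geq cr^{-1/2}.
\]
So $\coeff_{d}^{\ell}(P_{x})\to\infty$ uniformly in $x$, and Theorem \ref{thm:main} gives Item 2.

If $P$ is a nondegenerate polynomial, then by \eqref{eq:pointwise} some $q(\partial)P$ is nonzero at the origin, and hence almost everywhere. So Item 2 applies. If $P$ is degenerate, then $\Lambda_{\eta}(\lambda P)\geq|\int\eta|$ for all $\lambda$. This proves Item 1.
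\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sublevel}]
For real $u$ we have $\mathbf{1}_{\{|u|\leq1\}}\leq2\int_{-1}^{1}(1-|t|)e^{\ii tu}\,dt$. Take $u=(\varphi-\sum_{j}p_{j}\circ\ell_{j})/\eps$ and integrate over $B$. We get
\[
S_{B}(\varphi,\eps)\leq2\int_{-1}^{1}\Lambda_{\mathbf{1}_{B}}(t\varphi/\eps)\,dt.
\]
The right side tends to $0$ by Corollary \ref{cor:decay} and dominated convergence.
\end{proof}

\section{Arbitrarily slow decay -- the case of four maps on $\RR^{4}$}

We keep the notation of Proposition \ref{prop:slow}. The next lemma shows that every good rational approximation of $t$ produces a frequency with little cancellation. The bound depends on the denominator, and not on the frequency.

\begin{lemma}\label{lem:rounding}
Let $\tau\in(0,1)$ be rational with denominator $M$, and suppose that $\theta:=t-\tau$ satisfies $0<\theta<\frac{1}{100M}$. Then, for an absolute constant $c>0$,
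\[
\Lambda_{\eta}(P/\theta)\geq cM^{-6}\quad\text{and}\quad S_{B}(P,\theta)\geq cM^{-6}.
\]
\end{lemma}

\begin{proof}
For $z\in\RR^{2}$, let $[z]$ and $[z]_{M}$ be nearest points to $z$ in $\ZZ^{2}$ and in $M^{-1}\ZZ^{2}$, chosen measurably. Define
\[
R(u)=\det([u/\theta],u),\qquad R_{M}(u)=\det([u/\theta]_{M},u).
\]
Let $E$ be the set of $(x,y)\in B$ such that, with $a=[x/\theta]$ and $b=[y/\theta]$,
\[
|x/\theta-a|\leq\frac{1}{10M},\qquad|y/\theta-b|\leq\frac{1}{10M},\qquad|y|\leq\frac{1}{10M}.
\]
This is a product set $E_{1}\times E_{2}$. Since $\theta<\frac{1}{100M}$, its volume is at least $c'M^{-6}$.

On $E$ we have $[(x+y)/\theta]=a+b$. Moreover, $(x+ty)/\theta=x/\theta+\tau y/\theta+y$ is within $\frac{3}{10M}$ of $a+\tau b\in M^{-1}\ZZ^{2}$. So $[(x+ty)/\theta]_{M}=a+\tau b$. By bilinearity,
\[
\tau R(x+y)+(1-\tau)R(x)+(\tau^{2}-\tau)R(y)=\det(a+\tau b,x+\tau y).
\]
Consequently, on $E$,
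\begin{align*}
\Psi(x,y) & :=R_{M}(x+ty)-\tau R(x+y)-(1-\tau)R(x)-(\tau^{2}-\tau)R(y)\\
 & \phantom{:}=\theta\det(a+\tau b,y).
\end{align*}
Since $P(x,y)=\det(x+\tau y,y)$, we obtain
\[
|P-\Psi|=\theta\,\big|\det\big(x/\theta-a+\tau(y/\theta-b),\,y\big)\big|\leq\frac{\theta}{50}\quad\text{on }E.
\]
The function $\Psi$ is a sum of functions of the four maps, so $S_{B}(P,\theta)\geq\Vol(E)$. Likewise, $\mathbf{1}_{E_{1}}(x)\mathbf{1}_{E_{2}}(y)e^{-\ii\Psi/\theta}$ is a product of functions of the four maps, each bounded by $1$. Hence $\Lambda_{\eta}(P/\theta)\geq\cos(1/50)\Vol(E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
Each of the four row spaces has the form $\{(\alpha z,\beta z):z\in\RR^{2}\}$. The form $q(\xi,\zeta)=\det(\xi,\zeta)$ vanishes on all such spaces, and $q(\partial)P=2$. By Lemma \ref{lem:dual}, $P$ is nondegenerate.

Choose integers $1\leq e_{1}<e_{2}<\cdots$ recursively, so that $e_{i+1}\geq e_{i}+8$ and
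\[
r(\lambda)\leq2^{-7e_{i}}\quad\text{for all }\lambda\geq2^{e_{i+1}-1}.
\]
Let $t=\sum_{i}2^{-e_{i}}$. The $i$-th partial sum has denominator $M_{i}=2^{e_{i}}$, and the remainder satisfies
\[
0<\theta_{i}<2^{1-e_{i+1}}<\frac{1}{100M_{i}}.
\]
At $\lambda_{i}=1/\theta_{i}$ we have $r(\lambda_{i})\leq M_{i}^{-7}$. By Lemma \ref{lem:rounding}, both ratios in the proposition are at least $cM_{i}$ there, and $M_{i}\to\infty$.
\end{proof}

\end{document}
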